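\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\bu}{\mathbf u}
\newcommand{\ba}{\mathbf a}
\newcommand{\hg}{\hat g}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title[Blow-up for every generalized SQG equation]{Finite Time Blow-up from Smooth Data for Every Generalized SQG Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for every $\beta\in(0,2)$ the unforced active scalar equation with velocity $\nabla^\perp\Lambda^{\beta-2}\theta$ on $\R^2$ has a smooth, compactly supported solution which blows up in finite time. The 2D Euler equation, $\beta=0$, is therefore the exact endpoint of global regularity in this family. The equations govern the boundary trace in the inviscid 3D quasi-geostrophic systems with power law stratification, so all of these systems form singularities. The proof builds a cascade of filaments. Each one carries a weakly unstable wave whose critical layer stretches the next.
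\end{abstract}

\maketitle

\section{Introduction}

Let $a<1$ and $\mathcal L=\Delta+\partial_z(z^a\partial_z)$, where $\Delta$, $\nabla$ and $\nabla^\perp=(-\partial_2,\partial_1)$ act on $x\in\R^2$. The inviscid 3D quasi-geostrophic system with stratification $z^a$ reads
\[
\left\{\begin{array}{ll}
\partial_t(\mathcal L\Psi)+\nabla^\perp\Psi\cdot\nabla(\mathcal L\Psi)=0,& z>0,\\
\partial_t\theta+\nabla^\perp\Psi\cdot\nabla\theta=0,\qquad \theta=-z^a\partial_z\Psi,& z=0.
\end{array}\right.\tag{QG}
\]
Suppose that $\mathcal L\Psi=0$. In the variable $z^{1-a/2}$ this is the extension problem of Caffarelli and Silvestre \cite{cs}, and $\Psi|_{z=0}=c_a\Lambda^{\beta-2}\theta$ with $\Lambda=(-\Delta)^{1/2}$ and $\beta=2/(2-a)$. Up to a constant, (QG) becomes the generalized surface quasi-geostrophic equation
\begin{equation}\label{gsqg}
\partial_t\theta+u[\theta]\cdot\nabla\theta=0,\qquad u[\theta]=\nabla^\perp\Lambda^{\beta-2}\theta,\qquad 0<\beta<2 .
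\end{equation}
The case $\beta=1$ is SQG. The limiting case $\beta=0$ is the 2D Euler equation, whose smooth solutions are global \cite{wo}.

For $a=0$, Novack and Vasseur \cite{nv} proved that smooth solutions are global when the Ekman pumping term $\Delta\Psi$ is added to the boundary equation. Global weak solutions were obtained by Puel and Vasseur \cite{pv} without pumping, and by Hu \cite{hu} with pumping and degenerate stratification. The question of singularities without pumping goes back to Constantin, Majda, and Tabak \cite{cmt}. On the half-plane, blow-up for \eqref{gsqg} was proved by Kiselev, Ryzhik, Yao, and Zlato\v s \cite{kryz} for patches and small $\beta$, and by Zlato\v s \cite{z} for regular data and $\beta\le\frac12$. Both arguments rely on the wall. In the plane, C\'ordoba, Dom\'inguez, Lucas-Manch\'on, and Mart\'inez-Zoroa \cite{cdlm} obtained blow-up with an external force, and Hou, Qin, Sire, and Wu \cite{hqsw} with infinite energy.

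We prove the following.

\begin{theorem}\label{main}
For every $\beta\in(0,2)$ there are $\theta_0\in C_c^\infty(\R^2)$ and $T_*<\infty$ such that the solution of \eqref{gsqg} with datum $\theta_0$ is smooth on $[0,T_*)$ and
\[
\int_0^{T_*}\|\nabla u[\theta](t)\|_{L^\infty}\,dt=\infty .
\]
The solution stays bounded in $C^{\beta'}(\R^2)$ on $[0,T_*)$ for every $\beta'<\beta$.
\end{theorem}

Thus strengthening the Biot--Savart law by an arbitrarily small power of $\Lambda$ destroys global regularity, with no boundary and no force. Extending $\theta$ to $z>0$ gives the next statement.

\begin{corollary}
For every $a<1$, (QG) has a finite energy solution, with $\mathcal L\Psi=0$ and boundary datum in $C_c^\infty$, whose velocity gradient blows up in finite time. For $a=0$ its datum satisfies $\nabla_{z,x}\Psi_0\in H^s(\R^3_+)$ for all $s$, so the pumping term cannot be removed from the theorem of \cite{nv}.
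\end{corollary}

The solution is a sum of generations. Each is born as a front of tiny amplitude, and the older generations stretch it into a filament whose shear far exceeds their own. The profile of the front is chosen so that every instability of the filament has relative growth rate $O(\gamma)$, with $\gamma\ll1$. One unstable wave is seeded. At amplitude $A$ it creates hyperbolic points with rate $\sqrt A$ in a critical layer where the profile is constant. We can follow the wave until $\sqrt A$ is much larger than $\gamma$. The next generation, placed in that layer, is then stretched much faster than its feedback can destabilize its parent. The seeds and the new fronts are so small that they can all be moved back to time zero.

Cascades of filament instabilities in SQG were studied numerically by Held, Pierrehumbert, Garner, and Swanson \cite{hpgs} and by Scott and Dritschel \cite{sd}. Building a singularity from layers that amplify one another is the method of C\'ordoba and Mart\'inez-Zoroa \cite{cm}. Unforced cascades from smooth data were constructed for 3D Euler in \cite{oai,abc,swz} and for the porous media equation in \cite{zh}. From \cite{oai} we take the ideas of storing all perturbations in the datum and of using Gevrey expansions to beat exponential stability constants. In those equations the background amplifies waves of arbitrarily short wavelength, whereas here the required wavelength must first be produced by stretching. We also use the quadratic forms of Rayleigh and Arnold \cite{ar}, the expansions of Grenier \cite{gr}, and tangential regularity in the spirit of Chemin \cite{ch}.

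Section 2 fixes the parameters. Section 3 studies the wave on a straight front. Sections 4 and 5 follow one generation in a given external field. Section 6 closes the induction, and the appendix proves the basic energy estimates.

\section{Notation and Preliminaries}

Fix $\beta\in(0,2)$. Constants may depend on $\beta$ and on fixed orders of differentiation or expansion, but never on the generation. We call $h$ \emph{Gevrey at scale $b$} if $|\nabla^jh|\lesssim (j!)^2(C/b)^j$ for all $j$. Fix an even cutoff $0\le\chi\le1$, Gevrey at scale $1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$.

Write $u[h]=\nabla^\perp k*h$ with $k=c_\beta|x|^{-\beta}$. For $d\ge1$ put
\[
k_d=\chi(|x|/d)k,\qquad u_d[h]=\nabla^\perp k_d*h,\qquad u^d=u-u_d,\qquad \|h\|_E^2=\langle h,k*h\rangle .
\]
Equation \eqref{gsqg} is locally well posed in $H^m$, $m\ge4$, in both time directions \cite{ccw,cccgw}. The following estimates are proved in the appendix.

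\begin{prop}\label{basic}
For smooth compactly supported $\theta,h$ and divergence free $W$:
\begin{enumerate}
\item $|\langle\nabla^m\theta,\nabla^m(u[\theta]\cdot\nabla\theta)\rangle|\le C_m\|\nabla u[\theta]\|_\infty\|\nabla^m\theta\|_2^2$.
\item $|\langle k*h,W\cdot\nabla h\rangle|\lesssim\|\nabla W\|_\infty\|h\|_E^2$.
\item $\langle k*h,u[h]\cdot\nabla\theta\rangle=0$ and $|\langle k*h,u_d[h]\cdot\nabla\theta\rangle|\lesssim\|\theta\|_{C^1}\|h\|_E^2$.
\item $\|\nabla u[\theta]\|_\infty\lesssim\|\theta\|_\infty^{1-\beta/2}\|\nabla^2\theta\|_\infty^{\beta/2}$.
\end{enumerate}
\end{prop}

For an odd kernel $K$ we shall often use
\begin{equation}\label{sym}
\langle h,\ba\cdot K*h\rangle=\frac12\iint h(x)h(x')\,(\ba(x)-\ba(x'))\cdot K(x-x')\,dx\,dx' .
\end{equation}

Given a radius $\varrho_i$ for each variable, define
\begin{equation}\label{maj}
\|h\|_{(l)}=\sum_{|\nu|\le l}\frac{\varrho^\nu}{\nu!}\sup|\partial^\nu h|,
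\end{equation}
and let $[h]_{(l)}$ be the same sum without $\nu=0$. This norm is submultiplicative, and $\|\partial_ih\|_{(l-1)}\le(l/\varrho_i)\|h\|_{(l)}$. It is bounded on functions which are Gevrey at scale $b$ if the radii are at most $cb/l$. Comparison of Taylor polynomials gives the \emph{composition rule}: if $h$ is measured with radii $\varrho_i'$, and $[\Phi_i]_{(l)}\le\epsilon\varrho_i'$ with $\epsilon\le1$, then $[h\circ\Phi]_{(l)}\le\epsilon[h]_{(l)}$.

\begin{definition}
Let $P_0$ be large and $P_{j+1}=\exp((\log P_j)^2)$. The parameters of generation $n\ge1$ are
\[
(L,\ \gamma^{-1},\ T,\ G,\ d,\ r^{-1})=(P_{3n},P_{3n+1},\dots,P_{3n+5}),
\]
\[
w=\gamma^{2/3},\qquad N=T^3,\qquad R=(e^{L^-}T)^{1/\beta}/T .
\]
Superscripts $\pm$ refer to generation $n\pm1$. A quantity is \emph{negligible} if it is $O(G^{-c})$, and \emph{exponentially small} if it is $O(e^{-cN})$, for some $c>0$.
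\end{definition}

The number $P_0$ is chosen last. For any fixed $C,c>0$ we may then assume $P_j^C\le P_{j+1}$ and $P_{j+20}\le\exp(P_j^c)$. In particular, negligible quantities absorb factors $T^C$, and exponentially small ones absorb $R^Ce^{CT^2}$.

Each generation has its own units. In passing to the next generation, the units of length, time and $\theta$ are multiplied by $1/(R^+T^+)$, $1/T^+$ and $e^{-L}$. This preserves \eqref{gsqg}. Generation $1$ uses the original units.

\section{A Weakly Unstable Front}

If $\theta=F(Y)$ and $f=-F'$, the velocity is $(U(Y),0)$ up to a constant, where
\[
U(Y)=\int\big(k_1(Y-Y')-k_1(Y')\big)f(Y')\,dY',\qquad k_1'(Y)=-c\,\operatorname{sgn}(Y)|Y|^{-\beta}.
\]
When $f$ consists of unit masses at $\pm1$, the function $U$ is positive near $\pm1$. For $\beta<1$ this is the inequality $2^{1-\beta}<2$, which fails for the Euler equation. We can therefore fix an even, compactly supported Gevrey function $f_+\ge0$, concentrated near $\pm1$, whose velocity $U_+$ is positive on $\supp f_+$. We have $U_+(0)=U_+'(0)=0$. To the left of $\supp f_+$, the function $U_+$ is strictly increasing and is negative near $-\infty$. It has there a zero $Y_c$, with $U_c':=U_+'(Y_c)>0$.

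Let $f_-$ be the multiple of $\chi(2Y/w)$ with mass $\gamma^2$. Our profile is
\[
f=f_+-f_-,\qquad F(Y)=-\int_0^Yf .
\]
We call $\supp f_+$ the \emph{main fronts} and $\supp f_-$ the \emph{weak front}. Note that $\|F\|_{C^2}\lesssim1$ and $f_-\lesssim\gamma^{4/3}$. Also $U=U_++O(\gamma^{4/3})$ locally uniformly, and $(w\partial_Y)^jU=O(\gamma^{4/3})$ for $|Y|\lesssim w$.

Put $\cG_\kappa=(\kappa^2-\partial_Y^2)^{\beta/2-1}$, which has a positive kernel. The operator $\cA_+(\kappa)\eta=U_+\eta-\cG_\kappa(f_+\eta)$ is self-adjoint on $\cH_+=L^2(f_+dY)$ and has strictly positive essential spectrum. It increases strictly with $\kappa$ and is positive for large $\kappa$. Testing with $\eta=1$ shows that it is not positive for small $\kappa$. Hence the bottom of its spectrum vanishes at a unique $\kappa_0$, with derivative $c_0>0$. By the Perron--Frobenius theorem, $0$ is a simple eigenvalue of $\cA_+(\kappa_0)$ with a positive unit eigenvector $\eta_0$. Set
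\[
\psi_0=\cG_{\kappa_0}(f_+\eta_0)>0,\qquad \mu_0=\psi_0(0).
\]

Now let an affine flow compress the front to thickness $1/g(t)$ and shear it at rate $S(t)$. In the coordinates $X=x_1/g$, $Y=gx_2$, a perturbation $v$ of period $2\pi/\kappa_0$ in $X$ solves
\begin{equation}\label{cell}
\partial_tv+\big(g^{\beta-2}U+Sg^{-2}Y\big)\partial_Xv+\{\psi[v],F+v\}=0 .
\end{equation}
Here $\{\psi,v\}=\psi_Xv_Y-\psi_Yv_X$, and $\psi[\cdot]$ acts on the harmonic $e^{im\kappa_0X}$ as $g^{\beta-2}\cG_{|m|\kappa_0/g^2}$. We work on $[t_s,T^{1/50}]$, $t_s<0$. We assume, for constants $\sigma\in[(TL)^{-1},T^{-1}]$ and $S_0=O(1/T)$, that
\begin{equation}\label{sweep}
\begin{gathered}
g(t_s)^\beta\approx L^{1/4}/T,\qquad g(0)=1,\qquad |g'|+|S|\lesssim1/T\quad(t>0),\\
\sigma/2\le g'/g\le2\sigma,\qquad |S-S_0|\lesssim\sigma\quad(t<0).
\end{gathered}
\end{equation}

A \emph{seed} is a pair $(A_0,v^0)$ with $e^{-T^2}\le A_0\le e^{-\gamma^3T}$, $\supp v^0\subset\supp f$ and $\|v^0\|_{H^1}\le T^{C_0}$, where $C_0$ is a large constant. On $\cH=L^2(|f|dY)=\cH_+\oplus\cH_-$ define
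\[
\cA(\kappa,\varsigma)\eta=(U+\varsigma Y)\eta-\cG_\kappa(f\eta).
\]

\begin{lemma}[Linear Growth]\label{linear}
The operator $-i\kappa_0\cA(\kappa_0,0)$ has an eigenvalue $\lambda=\gamma\kappa_0\mu_0(1+O(\gamma^{1/3}))$, with an eigenvector $\bar\eta$ of norm $O(1)$ whose $\cH_+$ component is $\eta_0+O(\gamma^{1/3})$. There is a rate $\Gamma\ge0$, a function of $g(t)$ for $t<0$ and equal to $\re\lambda$ for $t\ge0$, such that the following holds with $A(t)=A_0\exp\int_{t_s}^t\Gamma$.
\begin{enumerate}
\item On the harmonic $m\neq0$, the propagator of the linearization of \eqref{cell} from $t'$ to $t\ge t'$ has $L^2$ norm at most $|m|T^CA(t)/A(t')$.
\item There is a seed, called \emph{tuned}, with $A(0)=\exp(-T^{1/100})$, such that the linear solution with $m=1$ and datum $A_0v^0$ equals $A(0)(f\bar\eta+O_{L^2}(T^{-9/10}))$ at $t=0$. As an element of $\R\times L^2$ it depends continuously on $g(t_s)$ and on $(g'/g,S)\in L^1$.
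\end{enumerate}
\end{lemma}

\begin{proof}
Take $m>0$. Write a linear solution as $v^\flat+f\eta$, where $v^\flat$ solves the equation without its nonlocal term, so that $|v^\flat|$ is constant in time. Then $\eta$ solves
\[
\partial_t\eta=-im\kappa_0g^{\beta-2}\cA(\kappa,Sg^{-\beta})\eta,\qquad\kappa=m\kappa_0/g^2,
\]
with a source bounded in $\cH$ by $mT^C\|v^\flat\|_2$. It therefore suffices to study this equation in $\cH$. The operator $\cA$ is symmetric for the indefinite form $[\eta,\eta']=\int f\eta\overline{\eta'}$. Its diagonal blocks are $\cA_+(\kappa)$ and $0$, up to $O(\gamma^{4/3}+|\varsigma|)$, and its other blocks are $O(\gamma)$.

\emph{The range $\kappa\ge\kappa_0+M\gamma$.} With $\delta=c\min(\kappa-\kappa_0,1)$ we have $\cA_+(\kappa)\ge4\delta$. For a large constant $M$, the form
\[
Q(\eta)=[(\cA(\kappa,S_0g^{-\beta})-2\delta)\eta,\eta]
\]
then satisfies $\delta\|\eta\|^2\le Q\lesssim\|\eta\|^2$. It is conserved when the coefficients are frozen and $S=S_0$. Both $\partial_\kappa\cG_\kappa$ and the commutator of $\cG_\kappa$ with $Y$ have norm $O(\kappa^{\beta-3})$. Hence $|Q'|\lesssim\sigma Q/\delta$ for $t<0$. Since $\int\sigma/\delta\,dt\lesssim\log T$, the propagator is bounded by $T^C$ in both time directions. For $t>0$ the same computation applies with $1/T$ in place of $\sigma$. This covers $m\ge2$ entirely.

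\emph{The range $m=1$, $\kappa=\kappa_0+\gamma q$, $0\le q\le M$.} Use the time $d\tau=\gamma\kappa_0g^{\beta-2}dt$ and put $\epsilon=\sigma/\gamma^2$. Then $-dq/d\tau\approx\epsilon$ and
\[
\partial_\tau\eta=-i\gamma^{-1}\cA(\kappa,0)\eta+O(\epsilon\|\eta\|).
\]
The operator $\gamma^{-1}(\cA(\kappa,0)-\cA_+(\kappa_0)\oplus0)$ is uniformly bounded and analytic for complex $|q|\le2M$. Its compression to $\mathbb C\eta_0\oplus\cH_-$ is within $O(\gamma^{1/3})$ of the operator which acts as
\[
\begin{pmatrix}c_0q&\mu_0\\-\mu_0&0\end{pmatrix}
\]
on the span of $\eta_0$ and the unit vector $1/\gamma\in\cH_-$, and vanishes on its complement. The eigenvalues of this matrix have product $\mu_0^2$, so they lie in a fixed annulus. On $\cH_+\ominus\eta_0$ we have $\gamma^{-1}\cA_+(\kappa_0)\gtrsim1/\gamma$.

Eliminating this last block by a Schur complement, we obtain Riesz projections $P_-,P_0,P_+$ for the spectrum inside, in, and outside the annulus. In $C^2([0,M])$ they are $O(\gamma^{1/3})$ close to the constant orthogonal projections on $\cH_-\ominus1$, the span, and $\cH_+\ominus\eta_0$. They are symmetric for $[\cdot,\cdot]$. So $n_\pm=(\pm[P_\pm\eta,\eta])^{1/2}\approx\|P_\pm\eta\|$ are conserved by the frozen flow, and $\cA$ has real trace and determinant on the range of $P_0$.

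Let $\mathcal N$ be the traceless part of $-i\cA/\gamma$ on that range. Then $\mathcal N^2=\Delta(q)$ is real and $C^2$ close to $\mu_0^2-(c_0q/2)^2$. Taking $q=0$ gives $\lambda$ and $\bar\eta$. Put $x=\langle P_0\eta,\eta_0\rangle$ and $y=\langle\mathcal NP_0\eta,\eta_0\rangle$, and remove the common phase generated by the trace. We obtain
\[
|x'-y|+|y'-\Delta x|+|n_+'|+|n_-'|\lesssim\epsilon\|\eta\|,\qquad\|\eta\|\approx|x|+|y|+n_++n_- .
\]
Let $\omega=\max(|\Delta|^{1/2},\epsilon^{1/3})$. The logarithmic derivative of $(\omega^2|x|^2+|y|^2+n_+^2+n_-^2)^{1/2}$ is bounded in absolute value by
\[
\sqrt{\Delta_+}+C\big(|\omega'|/\omega+\epsilon/\omega+\epsilon^{1/3}\mathbf 1_{|\Delta|\le\epsilon^{2/3}}\big).
\]
The second term has integral $O(\log T)$. We take $\Gamma=\gamma\kappa_0g^{\beta-2}\sqrt{\Delta_+}$ in this range and $\Gamma=0$ before it. This proves (1) for $t\le0$.

With frozen coefficients, the two arguments also give
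\begin{equation}\label{frozen}
\|e^{-itm\kappa_0\cA(|m|\kappa_0,0)}\|_{\cH\to\cH}\lesssim e^{t\re\lambda},\qquad t\ge0.
\end{equation}
For $0\le t\le T^{1/50}$ the coefficients are within $T^{-9/10}$ of the frozen ones. So (1) follows there from Duhamel's formula.

For (2), start with the growing eigenvector at the time when $\Delta=M'\epsilon^{2/3}$, where $M'$ is large. Backward from that time the solution is bounded by $T^C$. Forward, the variables $z_\pm=y\pm\omega x$ satisfy
\[
z_\pm'=\pm\omega z_\pm+O(\epsilon/\omega^2)(|z_+|+|z_-|+n_++n_-).
\]
The ratio $\rho=(|z_-|+n_++n_-)/|z_+|$ obeys $\rho'\le-\omega\rho+C(1+\rho)^2\epsilon/\omega^2$, and $\epsilon/\omega^2\le\omega M'^{-3/2}$. Thus $\rho\le1$ throughout, and $\rho=O(\epsilon)$ at $t=0$. Moreover $|z_+|$ has grown by $T^{O(1)}\exp\int\Gamma$.

Normalize the solution so that its $\bar\eta$ component at $t=0$ is $\exp(-T^{1/100})\bar\eta$. Since $\int_{t_s}^0\Gamma\approx\gamma^2/\sigma$, the corresponding $A_0$ is in the allowed range. The eigenvalue equation bounds $f\eta$ in $H^1$ at the starting time, at a cost $\gamma^{-C}$. Differentiating the linear equation in $Y$ carries this bound back to $t_s$ at a cost $T^C$. Every step is continuous in the coefficients.
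\end{proof}

Let $\tilde v^0$ be a Gevrey mollification of $v^0$ at a scale $T^{-C}$, small enough that (2) still holds. Let $\sum_{j\ge1}v_j$ be the formal solution of \eqref{cell} with datum $2A_0\re(\tilde v^0e^{i\kappa_0X})$, where $v_j$ is homogeneous of degree $j$ in the datum. Then $v_j$ has harmonics $|m|\le j$ and is supported within $1/T$ of $\supp f$.

Fix large constants $C_1$ and $J$. In what follows, the exponents in $T^C$ and $\gamma^{-C}$ do not depend on them. Put
\[
A_1=T^{-C_1},\qquad\vartheta=A\gamma^{-5/3},\qquad\sigma_*^2=2\kappa_0^2U_c'\psi_0(Y_c)A,\qquad\tau=2\sigma_*/\re\lambda .
\]
Define $t_w$ by $A(t_w)=A_1$ and $t_e$ by $\tau(t_e)=2L/\beta$. For a tuned seed, $t_w\approx T^{1/100}/\gamma$ and $t_e-t_w\lesssim\gamma^{-1}\log T$. Up to $t_e$ we have $A\lesssim\gamma^2L^2$ and $\vartheta\lesssim\gamma^{1/3}L^2$.

If $v$ has parts $v_\pm$ near the main and weak fronts, write
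\[
|v|_l=\|v_+\|_{H^l}+(w/\gamma)\|v_-(X,wY)\|_{H^l}.
\]

\begin{lemma}[Nonlinear Wave]\label{wave}
Let the seed be tuned, $t\in[t_w,t_e]$, and $v^J=\sum_{j\le J}v_j$. There is $p^J=Y+\sum_{j\le J}p_j$ such that:
\begin{enumerate}
\item $|v^J|_{30}\lesssim A$, and $v^J$ solves \eqref{cell} up to $O(\gamma^{-C}\vartheta^J)$ in $C^{20}$.
\item Within distance $2w$ of the fronts, $F+v^J-F(p^J)$ and the derivative of $p^J$ along the flow are $O(\gamma^{-C}\vartheta^J+T^{-1/3})$ in $C^{20}$.
\item $p^J-Y$ is $O(A)$ in $C^{20}$ near the main fronts. Near the weak front it is $O(w\vartheta)$ in $C^{20}$ of the variables $(X,Y/w)$.
\item Near $Y_c$, $\psi[v^J]=2A\psi_0(Y)\cos(\kappa_0X+t\im\lambda)+O(\gamma^{1/4}A)$ in $C^2$, up to a constant.
\end{enumerate}
Statements (1)--(3) persist if $v_j,p_j$ are multiplied by $c^j$ with $0\le c\le1$.
\end{lemma}

\begin{proof}
First freeze $g=1$, $S=0$. Let $\bar v_1=2A(0)\re(f\bar\eta e^{\lambda t+i\kappa_0X})$. We seek $\bar v_j$ as a combination of $e^{zt+im\kappa_0X}$ with $z=j\re\lambda+im\im\lambda$. For $j\ge2$ we must solve
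\[
(z+im\kappa_0U)v-im\kappa_0f\cG_{|m|\kappa_0}v=h .
\]
We claim that $|v|_l\lesssim\gamma^{-1}|h|_l$. This is clear for $m=0$. Otherwise write $v=v^\flat+f\eta$ with $v^\flat=h/(z+im\kappa_0U)$. The denominator has size $1$ on the main fronts and $\gamma$ on the weak front, so $\|\cG v^\flat\|_\cH\lesssim|h|_0$. By \eqref{frozen}, $\|\eta\|_\cH\lesssim\gamma^{-1}|h|_0$, which proves the case $l=0$. Higher $l$ follow from the equation. On the main fronts $\cG$ gains derivatives, and on the weak front the self-interaction has norm $O(\gamma^{4/3})\ll\gamma$.

Since $|\{\psi[v],v'\}|_l\lesssim w^{-1}|v|_{l+3}|v'|_{l+3}$, induction gives $|\bar v_j|_l\lesssim A\vartheta^{j-1}$.

Next solve the transport equation for $Y+\sum p_j$ in the same formal series. Do so on a fixed neighborhood of the main fronts and on $|Y|\le5w$, and cut off outside. This only involves division by $z+im\kappa_0U$. It gives $p_j=O(A\vartheta^{j-1})$ and $p_j=O(w\vartheta^j)$ in the two regions. The series $F(Y+\sum p_j)$ and $F+\sum\bar v_j$ solve the same uniquely solvable transport recursion, so they coincide. This proves the lemma with $\bar v_j$ in place of $v_j$.

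It remains to show that $\|v_j-\bar v_j\|_{H^l}\le T^{-1/2}A^j$ on $[t_w,t_e]$. Lemma \ref{linear}(1) and differentiation in $Y$ give $\|v_j(0)\|_{H^l}\le T^{C_{j,l}}A(0)^j$. We claim that for $t\ge0$
\[
\|v_j-\bar v_j\|_{H^l}\le A^j\big(\gamma^{-C_{j,l}}T^{-3/4}+T^{C_{j,l}}e^{-t\re\lambda/2}\big).
\]
For $j=1$, $l=0$ this follows from Lemma \ref{linear}(2), \eqref{frozen} and Duhamel's formula. For $j=1$ and larger $l$, induct on $l$. The nonlocal term is of lower order, and free transport grows polynomially while $A$ grows like $e^{t\re\lambda}$. For $j\ge2$, induct on $j$. The frozen propagator grows in $H^l$ at most like a polynomial times $e^{t\re\lambda}$, which is slower than $A^j$.
\end{proof}

\section{Formation of the Filament}

In this section and the next, $\theta$ is one generation in its own units. It is transported by $V+u[\theta+\theta^+]$, where $V$ is the velocity of the older generations and $\theta^+$ is the sum of the younger ones. All estimates are \emph{a priori}. They hold on any initial time interval on which the solution is smooth and the hypotheses are satisfied, and $V$ is regarded as given.

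\begin{enumerate}
\item[(H1)] The interval starts at the birth time $t_b$ and has length at most $TL^{1/4}$. We have $\theta(t_b)=\chi_0F(p_0)$, with $p_0$ affine, $0\le\chi_0\le1$, $|\nabla^j\chi_0|\le(j!)^2R^{-j}$ and $|\supp\chi_0|\le R^2T^3$.
\item[(H2)] $V$ is divergence free and $\|\nabla V\|_\infty\lesssim1/T$. Call a curve \emph{admissible} if it starts within distance $R$ of $\supp\chi_0$ and $|\dot x-V|\le R^{1-\beta/4}$. Admissible curves stay in sets of diameter at most $R^5$ on which $|\nabla^jV|\le(j!)^2R^{1-j}$ for $j\ge2$.
\item[(H3)] There are a continuous nondecreasing $\hg\lesssim1$ with $\hg(t_b)=1/(rRT)$, and symmetric convex sets $\cC_t$ lying between the discs of radii $c/\hg$ and $T/\hg$. We have $|W\cdot\nabla p_0|\le1$ on $\cC_{t_b}$. If $\dot W=\nabla V\,W$ along an admissible curve and $W(t)\in\cC_t$, then $W(t')\in\cC_{t'}$ for $t'\le t$.
\end{enumerate}
Note that
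\begin{equation}\label{speed}
\|u[h]\|_\infty\le R^{1-\beta/3}\quad\text{if}\quad\|h\|_{C^2}\le T,\quad|\supp h|\lesssim R^2T^3 .
\end{equation}

The \emph{seeding time} $t_s$ is defined by $\hg(t_s)^\beta=L^{1/4}/T$. Before $t_s$ we have $\theta^+=0$. Let $k^\circ$ be $k$ with the Fourier cutoff $\chi(|\xi|/T^{10})$. We define the \emph{base} $\theta_b$, with datum $\theta(t_b)$, as the scalar transported by
\[
u_b=\begin{cases}V+\nabla^\perp k^\circ*\theta_b,&t<t_s,\\ V+u^d[\theta+\theta^+]+\nabla^\perp(\chi(|x|/d)k^\circ)*\theta_b,&t\ge t_s.\end{cases}
\]
Since $k^\circ$ is smooth, this is an ordinary differential equation for the flow map. After $t_s$ the far field of the true solution is treated as given. This matters when $\beta<1$, because the far field then displaces the filament by many times its thickness.

Let $\Xi$ be the inverse flow of $u_b$, and put $p=p_0\circ\Xi$, $\chi_b=\chi_0\circ\Xi$. Let $\zeta$ solve
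\[
(\partial_t+u_b\cdot\nabla)\zeta=-(\nabla V)^{\mathsf T}\zeta,\qquad\zeta(t_b)=\nabla p_0,
\]
and set
\[
B_t(x)=\{W\in G\,\cC_t:\ |W\cdot\zeta(t,x)|\le1/T\}.
\]
Write $|\nabla^jh|_B$ for the supremum of $|\nabla^jh(x)(W_1,\dots,W_j)|$ over $W_i\in B_t(x)$, and over $x$ in the image under the base flow of the $R$-neighborhood of $\supp\chi_0$. The value of a velocity field is measured in the norm with unit ball $B_t(x)$.

\begin{lemma}[Tangential Regularity]\label{base}
For $1\le j\le T^8$,
\[
|\nabla^j\theta_b|_B+|\nabla^jp|_B+r^{-1/2}R^{-1}|\nabla^j\Xi|_B\lesssim2^j(j!)^2 .
\]
The quantities $|\nabla p-\zeta|_B$ and $|\nabla^jp|_B$, $2\le j\le30$, are negligible. Within distance $d^2/\hg$ of a point of $\supp\chi_b$, $\zeta$ varies by at most $r^{1/3}\hg$. If $t\ge t_s$ and $|\zeta(t,x)|\approx\hg$, the Euclidean length of $\nabla^j(u_b-V)(x)(W_1,\dots,W_j)$ is at most $T^C2^j(j!)^2$ for $W_i\in B_t(x)$.
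\end{lemma}

\begin{proof}
Let $N_b\ge T^9$ be a power of $T$, chosen below. Let $E_j$ be the sum of $|\nabla^jh|_B/(j!)^2$ over the transported scalars $h=\theta_b$, $p$, $r^{-1/2}\chi_b$ and $r^{-1/2}\Xi/R$, and put $E_0=1$. Initially $\sum E_j\lesssim1$. We argue by continuity, assuming the conclusions with worse constants. In particular, base trajectories are admissible by \eqref{speed}.

The main claim is that, with a negligible $\delta$,
\begin{equation}\label{gain}
\frac{|\nabla^j(u_b-V)|_B}{(j!)^2}\le
\begin{cases}\delta(4^{-j}+E_{j-1}+E_j+E_{j+1}),&1\le j<N_b,\\ \delta(4^{-j}+E_{j-1})+T^CE_j,&j=N_b,\end{cases}
\end{equation}
where $C$ does not depend on $N_b$.

To prove it, fix $x$ and take $1/\hg$ as the unit of length. This multiplies rates by $\hg^\beta\lesssim1$. Up to factors $T^C$, the set $B_t(x)$ is a rectangle of length $G$ perpendicular to $\zeta$ and of width $b=\min(G,1/|\zeta|)\gtrsim1$. Let $y$ be the variable of the kernel. For $|y|\ge d^{1/2}$ put all derivatives on the kernel, and do the same for $u^d[\theta+\theta^+]$. This contributes $G^Cd^{-\beta/2}4^{-j}$.

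For $|y|\le2d^{1/2}$ the sets $B_t(x-y)$ agree up to a factor $1+r^{1/4}$, so we may freeze the $W_i$. We must estimate the velocity of $h=\nabla^j\theta_b(W_1,\dots,W_j)$. Outside $\{|p|\le2\}$ only $\chi_b$ is differentiated, which gains $r^{1/2}\ll d^{-C}$.

Suppose that $b<G$. Then $\{|p|\le2\}$ meets each line parallel to $\zeta$ in a set of length $O(b)$, because $|\nabla p-\zeta|_B$ is negligible. For the tangential component, let the derivative in $\nabla^\perp$ fall on $h$ when $|y|\le b$ and on the kernel otherwise. For the normal component, do the same with threshold $G$. Up to powers of $T$ and the factor $(j!)^2(E_j+E_{j+1})$, the two components are bounded by
\[
b^{1-\beta}\qquad\text{and}\qquad G^{-1}\Big(b^{2-\beta}+b\int_b^Gy^{-\beta}dy\Big)+bG^{-\beta}.
\]
Divided by $G$ and $b$ respectively, both are $O(G^{-\beta/2})$.

If $b=G$, the same bounds hold for $|y|\le G$. For $|y|>G$ we move one of the $W_i$ onto the kernel as well, which produces the term $E_{j-1}$. When $j=N_b$ we keep $\nabla^\perp$ on the kernel everywhere, and the Fourier cutoff gives the factor $T^C$. This proves \eqref{gain}. The case $b\approx1$ also gives the last assertion of the lemma.

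Now differentiate the transport equations $j$ times and evaluate on vectors solving $\dot W=\nabla V\,W$. By (H3), such vectors remain in $B$ backward in time. The terms with $\nabla V$ cancel. Those with higher derivatives of $V$ are $O(rG^C)$ by (H2). Put
\[
\mathcal E=\sum_{1\le j\le N_b}e^{-jP(t-t_b)/N_b}E_j .
\]
The Leibniz rule and \eqref{gain} bound $\mathcal E'$ by a negligible multiple of $(1+\mathcal E)^2$, except for the single term $T^CE_{N_b}E_1$. The weight absorbs that term if $P=T^{C+1}$. Choose $N_b\ge2PT^2$, so that the weights are at least $2^{-j}$. Then $\mathcal E$ stays bounded.

The equations for $\nabla p-\zeta$ and for $\nabla^jp$, $j\ge2$, have zero data and negligible sources. The equation for $\nabla\zeta(W,W')$, with $W\in B$ and $W'\in\cC$, has zero datum and source $O(rG^C)$. These facts close the continuity argument.
\end{proof}

Two consequences will be used. First, $\|\nabla^j\theta_b\|_\infty\lesssim\hg^j$ for $j\le2$, and $\|\theta_b\|_{C^{30}}\le\gamma^{-C}$. Second, the bound on derivatives of order about $N$ shows that replacing $k^\circ$ by $k$ makes an exponentially small error.

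We now single out a base trajectory $x_*(t)$, the \emph{site}. Along it put $g=|\zeta|$, $\mathbf n=\zeta/g$, $\mathbf e=-\mathbf n^\perp$ and $S=\mathbf e\cdot\nabla V\mathbf n+\mathbf n\cdot\nabla V\mathbf e$.
\begin{enumerate}
\item[(H4)] The site starts on $\{p_0=0\}$, at distance at least $R$ from $\{\chi_0\ne1\}$. For $t\ge t_s$ we have $g\approx\hg$, and \eqref{sweep} holds after a translation of time.
\end{enumerate}
For $t\ge t_s$ we use the area preserving coordinates
\[
x=x_*+gX\mathbf e+g^{-1}Y\mathbf n .
\]
Let $\bu$ be the velocity of the base flow in these coordinates. The linear part of $V$ contributes $(Sg^{-2}Y,0)$ to $\bu$. The disc $|x-x_*|\le d^2$ is called the \emph{window}.

\begin{lemma}[Local Structure]\label{local}
In the window, $\theta_b=F(p)$ and $\nabla p-(0,1)$ is negligible in $C^{20}$. For $1\le i+j\le T^8$,
\[
|\partial_X^i\partial_Y^j(\theta_b,p,\bu)|\le((i+j)!)^2T^{C(i+j)}G^{-i}.
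\]
On $|X|\le4G^{1/4}$, $|Y|\le|Y_c|+1$, the functions $\theta_b-F(Y)$ and $\bu-(g^{\beta-2}U+Sg^{-2}Y,0)$ are negligible in the norm \eqref{maj} with $l\le T^7$ and radii $(2G^{1/8},T^{-C})$.
\end{lemma}

\begin{proof}
In the window $\Xi$ varies by $o(R)$, so $\chi_b=1$. The first two statements then restate Lemma \ref{base}.

For the last one, $X$ derivatives gain $G^{-1}$, so it suffices to consider $X=0$. We have $\bu(0)=0$ and $\partial_Y\bu_2=-\partial_X\bu_1$, which handles $\bu_2$. The function $\theta_b-F(Y)$ is bounded, and it is negligible in $C^3$ on a disc of radius $G^c$. Since $\nabla^2k$ is integrable at infinity, the error in $\partial_Y\bu_1$ is negligible. The $j$-th derivatives are handled by interpolation between orders $0$ and $2j$.
\end{proof}

\begin{lemma}[Crude Stability]\label{crude}
Let $\tilde u$ be $u$ or $u_d$. On a subinterval, let $h$ solve $\partial_th+(W+\tilde u[h])\cdot\nabla h=0$, and let $h'$ solve it up to an error exponentially small in $L^2$. Assume that $W$ is divergence free, $\|\nabla W\|_\infty+\|h'\|_{C^2}\lesssim1$ and $\|h'\|_{H^{10}}\le e^{CT^2}$. Assume that the supports have diameter $O(R^5)$ and that $\nabla W$ is bounded in $C^{10}$ on them. If initially $\|h\|_{H^{10}}\le e^{CT^2}$ and $\|h-h'\|_2$ is exponentially small, then $\|h\|_{H^{10}}\le e^{CT^2}$ and $\|h-h'\|_{H^9}$ is exponentially small throughout.
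\end{lemma}

\begin{proof}
As long as $\|h-h'\|_{H^9}\le1$, Proposition \ref{basic} shows that $\|h\|_{H^{10}}$ and $\|h-h'\|_E$ grow at rate $O(1)$, up to the error term. The interval is shorter than $T^2$. Interpolation closes the argument.
\end{proof}

In particular, $\theta-\theta_b$ is exponentially small before $t_s$.

\section{Growth of the Wave}

At time $t_s$ we make a \emph{kick}. We add to $\theta$ the function
\begin{equation}\label{kick1}
2A_0\,\chi(X/G^{1/4})\re\big(\tilde v^0(Y)e^{i\kappa_0X}\big),
\end{equation}
and we create the next generation,
\begin{equation}\label{kick2}
\theta^+(t_s)=e^{-L}\,\chi\Big(\frac X{G^{1/6}}\Big)\chi\Big(\frac{Y-Y_c}\gamma\Big)F^+\Big(\frac{Y-Y_c}{r^+}\Big).
\end{equation}
Let $\Omega^+=\{|X|\le G^{1/5},\ |Y-Y_c|\le\gamma^{1/2}\}$. Our last hypothesis is:
\begin{enumerate}
\item[(H5)] No other kick occurs before $t_w$. At all times $|\theta^+|\lesssim e^{-L}$ and $\supp\theta^+\subset\Omega^+$.
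\end{enumerate}
If the seed is tuned we work up to $t_e$. Otherwise we stop at $\min(0,t_w)$. Put
\[
v_a=\sum_{j\le J}\chi(X/G^{1/4})^jv_j .
\]

Before $t_w$ the filament lives so long that any error at an unstable wave number must be exponentially small. We obtain this accuracy by keeping all errors close to the harmonics of $\kappa_0$.

\begin{lemma}[Slow Modulation]\label{slow}
For $t\le t_w$ there is $v$ such that $\theta-\theta_b-v$ is exponentially small in $H^9$,
\[
\|v\|_{C^{20}}\le T^CA_1,\qquad\|v-v_a\|_{C^{20}}\le A_1^{J/2},
\]
and $v$ is supported where $\operatorname{dist}(p,\supp f)\le2/T$ and $|X|\le T^Cd$.
\end{lemma}

\begin{proof}
\emph{Step 1: families.} We consider functions $h(X,Y,s)$ which are invariant under $(X,s)\mapsto(X+2\pi/\kappa_0,s-2\pi/\kappa_0)$. The equation acts at fixed $s$, and $s=0$ is the case of interest. In $\theta_b$, in $\bu$ and in all cutoffs we replace $X$ by $X+s$, but we leave the factors $e^{im\kappa_0X}$ unchanged.

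Let $\Pi_mh$ be the average of $h(X+\varphi,Y,s-\varphi)e^{-im\kappa_0\varphi}$ over a period in $\varphi$. These projections commute with derivatives and with the linearization at the base, and
\begin{equation}\label{proj}
(\partial_X-\partial_s)\Pi_m=im\kappa_0\Pi_m .
\end{equation}
We use the norms \eqref{maj} with $l\le10N^2$ and radii $(\varrho_1,\varrho_2,G^{1/8})$. Here $\varrho_2\ll\varrho_1$ are small negative powers of $T$. Put
\[
\tn{h}_l=\sup_t\Big(\|\Pi_0h\|_{(l)}+\frac{A_1}{A(t)}\|(1-\Pi_0)h\|_{(l)}\Big).
\]
Since $A\le A_1$, this norm is submultiplicative up to a constant.

We make two modifications. First, we discard the harmonics $|m|>M_0:=T^7/\varrho_1$. Second, we split $k_d=k_{d_0}+(k_d-k_{d_0})$, with $d_0$ a large power of $T$, and keep only $\Pi_0$ of the field generated by the second kernel. Applying \eqref{proj} $N$ times shows that both errors are exponentially small on bounded sets of $\|\cdot\|_{(2N)}$. For the second one, the $X$ derivatives fall on the kernel. Call the modified velocity $\tilde u$.

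All perturbations below are supported in $\{|p|\le2\}$, along which $\nabla k$ is integrable at infinity. So $\tilde u$ has norm at most $T^C$, with a loss of two derivatives.

\emph{Step 2: the new generation.} The function \eqref{kick2} varies on the scale $r^+\ll1/G$, so it must be treated in Lagrangian variables. Let $\tn{v}_l\le T^CA_1$, and let $\Phi(t,\alpha,s)$ be the flow of $\bu+\tilde u[v]$ near the support of \eqref{kick2}. By Lemma \ref{local} this field is a shear plus $O(T^CA_1)$.

Measure functions of $(\alpha,s)$ with radii $((r^+)^2,(r^+)^2,G^{1/8})$. By the composition rule,
\[
\tfrac d{dt}[\Phi_2]\le T^CA_1,\qquad\tfrac d{dt}[\Phi_1]\le T^C([\Phi_2]+A_1).
\]
The equation for $D\Phi$ has the same triangular form. Hence $[\Phi]+[D\Phi]\le T^CA_1$. Also, $D\Phi$ is within $T^CA_1$ of a unipotent triangular matrix with entries $O(T^C)$. Writing $\Phi(\alpha)-\Phi(\alpha-y)$ as an integral of $D\Phi\,y$, we conclude that for each fixed $y$
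\[
\big\|k_d\big(\Phi(\alpha)-\Phi(\alpha-y)\big)\big\|_{(l-3)}\le T^C|y|^{-\beta},
\]
where $k_d$ is expressed in the coordinates $(X,Y)$. The integral operator $\mathcal K$ with this kernel therefore has norm at most $G^C$.

The equation for $\Theta=\theta^+\circ\Phi$ is $\partial_t\Theta+\{\mathcal K\Theta,\Theta\}=0$, and its datum has norm $O(e^{-L})$. Each Picard step loses one derivative and gains $e^{-L}(r^+)^{-C}$. After $N$ steps the error is exponentially small.

Let $u^+(v)$ be the velocity which this approximation generates near the fronts, modified as in Step 1. Its stream function is $\int k_d(x-\Phi(\alpha))\Theta(\alpha)\,d\alpha$, and the kernel is not singular there. The composition rule gives
\begin{equation}\label{blob}
\tn{u^+(v)}_{l-2N}\le e^{-L/2},\qquad\tn{u^+(v)-u^+(v')}_{l-2N}\le e^{-L/2}\tn{v-v'}_l .
\end{equation}
To obtain the weight and the Lipschitz bound, run the same estimate up to time $t$ with two more parameters in $[0,1]$. The first multiplies $(1-\Pi_0)v$ and has radius $A_1/A(t)$. When it vanishes, so does $(1-\Pi_0)u^+$. The second interpolates between $v$ and $v'$ and has radius $A_1/\tn{v-v'}_l$.

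\emph{Step 3: an approximate inverse.} Let
\[
\mathcal Mh=\partial_th+\bu\cdot\nabla h+\tilde u[h]\cdot\nabla\theta_b .
\]
We define an operator $\mathcal S$ which produces solutions vanishing at $t_s$.

On the range of $\Pi_0$, let $\mathcal S$ invert $\partial_t+\bu\cdot\nabla$. It is bounded by $T^C$, because Lemma \ref{local} makes $[\bu_1]/G^{1/8}$ and $[\bu_2]/\varrho_2$ negligible. The omitted term $\tilde u[h]\cdot\nabla\theta_b$ is negligible. Indeed $\partial_X\theta_b$ is negligible. So is $\tilde u_2[h]$, as one sees by using $\partial_Xh=\partial_sh$ at distances below $G^{1/8}$ and the decay of the kernel beyond.

On the range of $\Pi_m$, $0<|m|\le M_0$, let $\mathcal S$ solve the linearization of \eqref{cell} in $Y$ for each $(X,s)$. It commutes with $\partial_X$ and $\partial_s$. The commutators with $Y$ derivatives have total size $M_0T^C\varrho_2$, and are absorbed when $\varrho_2$ is small. Lemma \ref{linear}(1) and Sobolev embedding in $Y$ bound $\mathcal S$ by $T^C$ in $\tn{\cdot}$. For functions supported in $|X+s|\le3G^{1/4}$, the difference between this equation and $\mathcal M$ is negligible. This follows from Lemma \ref{local}, from \eqref{proj}, and from
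\[
h(X-X',Y,s)=e^{-im\kappa_0X'}h(X,Y,s-X'),
\]
in which $s-X'$ may be replaced by $s$ when $|X'|\le T^C$.

Thus $\mathcal S$ has norm at most $T^C$ and $\mathcal{MS}-1$ is negligible, each with a loss of at most ten derivatives.

\emph{Step 4: iteration.} Let
\[
\mathcal R(v)=\sum_{|m|\le M_0}\Pi_m\Big(\partial_tv+\bu\cdot\nabla v+(\tilde u[v]+u^+(v))\cdot\nabla(\theta_b+v)\Big).
\]
The estimates of Step 3 bound the $j$-th term of $v_a$ by $(T^CA_1)^j$. They also give $\tn{\mathcal R(v_a)}\le(T^CA_1)^{J+1}$. Here the cutoff is frozen in the velocity of the zeroth harmonic, with error $T^C\int\min(1,|y|G^{-1/4})\langle y\rangle^{-1-\beta}dy$, which is negligible.

Starting from $v_a$, iterate $v\mapsto v-\mathcal S\mathcal R(v)$. By Step 3 and \eqref{blob}, each step multiplies the residual by at most $T^CA_1\le\frac12$ and loses at most $3N$ derivatives. It enlarges the support by a negligible amount in $p$. In $X$ it enlarges the support by at most $T^Cd$, and by at most $T^C$ for the nonzero harmonics. We may therefore take $N$ steps, after which the residual is exponentially small.

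Set $s=0$ and apply Lemma \ref{crude} to $\theta+\theta^+$, with $W=V+u^d[\theta+\theta^+]$. The true and approximate velocities are then exponentially close. The transport equation gives the same for $\theta$ alone.
\end{proof}

After $t_w$ the next generation is strongly stretched, and its field is no longer slowly modulated. We use instead that every instability of the front is weak.

\begin{lemma}[Weak Instability]\label{weak}
Let the seed be tuned. On $[t_w,t_e]$ there is $v$, supported in the window where $\operatorname{dist}(p,\supp f)\le w$, such that $\theta-\theta_b-v$ is exponentially small in $H^9$ and $\|v-v_a\|_{C^8}\le\gamma^{20}$.
\end{lemma}

\begin{proof}
Let $u^+=\nabla^\perp(\phi\,k_d*\theta^+)$, where the cutoff $\phi$ vanishes on a small fixed neighborhood of $\Omega^+$ and equals $1$ outside a slightly larger one. By (H5), $u^+$ is negligible in $C^{20}$. As long as $\theta$ is constant on the larger neighborhood, we may use $u^+$ in place of $u_d[\theta^+]$ in its equation. This is verified at the end of the proof.

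Let $X_*=T^Cd\ge Nd$ exceed the extent of $v(t_w)$ and of $u^+$, and put $\varpi=\chi(X/(3X_*))$. Continue $v$ as the solution of
\begin{equation}\label{pert}
\partial_tv+(\bu+u_d[v]+u^+)\cdot\nabla v+\varpi\,(u_d[v]+u^+)\cdot\nabla\theta_b=0,
\end{equation}
where $\nabla\theta_b$ is restricted to the window. The estimates below show that it exists up to $t_e$.

Put $\theta_a=\theta_b+v_a$, $p_a=p+\sum_{j\le J}\chi(X/G^{1/4})^jp_j$ and $h=v-v_a$. Let $\mathcal D$ be the material derivative in \eqref{pert}. By Lemmas \ref{wave} and \ref{local},
\begin{equation}\label{err}
\mathcal Dh+\varpi\,u_d[h]\cdot\nabla\theta_a=O(\gamma^{-C}\vartheta^J+G^{-c})\quad\text{in }C^{12}.
\end{equation}

All norms in this proof are uniformly local in $X$. We assume $\|h\|_{H^{10}}\le\gamma^M$, where $M$ is large and $J$ is chosen after $M$. Then $\mathcal Dp_a$ and $\theta_a-F(p_a)$ are $O(\gamma^{M-C})$ in $C^3$ near the fronts. In particular, the support condition propagates.

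\emph{The $L^2$ estimate.} Let $\omega=|f(p_a)|+\mu$, where $\mu$ is a power of $\gamma$ chosen before $M$. Put
\[
\eta=h/\omega,\qquad h_\pm=f_\pm(p_a)\eta,\qquad\ba=\varpi\nabla p_a,\qquad I=\int\omega\eta^2 .
\]
We first ignore the localization. The terms containing $\mathcal D\omega$ or $\nabla(\theta_a-F(p_a))$ are $O(\gamma^{M-C}I)$, by \eqref{sym}. Apart from these and the source,
\[
\tfrac12I'=\int(h_+-h_-)\,\ba\cdot u_d[h_++h_-+\mu\eta].
\]
We have $\|h_+\|_2^2\lesssim I$, $\|h_-\|_2^2\lesssim\gamma^2w^{-1}I$ and $\mu\|\eta\|_2^2\le I$. We apply Schur's test to each term.
\begin{itemize}
\item On the main fronts, $\nabla p_a$ is constant up to $O(A)$ in $C^1$, and $|\nabla\varpi|\le1/d$. By \eqref{sym}, the term with $h_+$ twice is $O(AI)$.
\item On the weak front, the oscillation of $\nabla p_a$ over a distance $y$ is $O(\vartheta\min(1,y/w))$. By \eqref{sym}, the term with $h_-$ twice is $O(\gamma^2w^{-\beta}\vartheta I)$. This is $O(\gamma I)$ because $\beta<2$.
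\item In the mixed terms the kernel is bounded and integrable in $X$, and the weak front has thickness $O(w)$. They are $O(\sqrt w\,\|h_+\|_2\|h_-\|_2)=O(\gamma I)$.
\item In the term with $\mu\eta$, split the kernel at radius $\epsilon$. By \eqref{sym} with coefficient $f(p_a)\ba$, the inner part is $O(\gamma^{-C}\epsilon^{2-\beta}I)$. The outer part is $O(\epsilon^{-1}\sqrt\mu\,I)$. Choose $\epsilon$, and then $\mu$, so that both are $O(\gamma I)$.
\end{itemize}

To localize, insert the weight $\exp(-\langle X-X_0(t)\rangle/\ell)$, where $X_0$ follows the base flow along $\{p=0\}$. Integrate in time and take the supremum over $X_0$. The weight changes along the flow at relative rate $O(\gamma^{-C}/\ell+G^{-c})$. At distances below $\sqrt\ell$ it adds $O(y/\ell)$ to the oscillations above. Beyond $\sqrt\ell$ the kernel has integral $O(\ell^{-\beta/2})$ along the front. All these errors are $O(\gamma I)$ when $\ell$ is a large power of $1/\gamma$.

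Thus the growth rate is at most $C_2\re\lambda$, with $C_2$ independent of $J$. For $J>4C_2$, Lemma \ref{slow} and \eqref{err} give
\begin{equation}\label{l2}
\|h\|_{L^2}\le\gamma^{-C}\Big(A_1^{-C_2}\big(A_1^{J/2}+G^{-c}\big)+\vartheta^J\Big)\le\gamma^{J/4-C}.
\end{equation}

\emph{The $H^{10}$ estimate.} The vector fields $Z_0=\nabla^\perp p_a\cdot\nabla$ and $Z_1=(\partial_Yp_a)^{-1}\partial_Y$ form a frame. Near the fronts,
\[
[\mathcal D,Z_0]=O(\gamma^{M-C})\nabla,\qquad[\mathcal D,Z_1]=O(\gamma^{-C})Z_0+O(\gamma^{M-C})\nabla .
\]
The first commutator is $\nabla^\perp(\mathcal Dp_a)\cdot\nabla$, and the second formula holds because $Z_1p_a=1$.

Apply $Z_0^{10-j}Z_1^j$ to \eqref{err} and test with $h_j=Z_0^{10-j}Z_1^jh$. The terms in which all derivatives fall on $u_d[h]$ are handled by \eqref{sym}, which leaves an operator of order $\beta-2$. Commuting $u_d$ with the vector fields gives order at most $8+\beta$. With $\delta=\min(1,2-\beta)$ and $h_{-1}=0$, we get
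\[
\tfrac d{dt}\|h_j\|_2^2\le\gamma^{-C}\|h_j\|_2\big(\|h_{j-1}\|_2+\|h\|_{H^{10-\delta}}+\gamma^{J/4}\big)+\gamma^{M-C}\|h\|_{H^{10}}^2 .
\]
Integrate successively in $j$, and interpolate $H^{10-\delta}$ between $L^2$ and $H^{10}$. For large $M$, \eqref{l2} yields $\|h\|_{H^{10}}\le\gamma^{J/4-C}$. This closes the bootstrap when $J$ is large.

\emph{Removal of $\varpi$.} Estimate \eqref{pert} in the global $L^2$ norm with weight $\exp((|X|-X_*)_+/d)$. The kernel has range $2d$, so by \eqref{sym} the growth rate is at most $\gamma^{-C}$. Hence $v$ is exponentially small in $L^2$ on $|X|\ge2X_*$, and by interpolation in $H^9$. So $\theta_b+v$ solves the equation of $\theta$ up to an exponentially small error, and Lemma \ref{crude} applies.

Finally, the true velocity differs from $u_b$ by an exponentially small amount before $t_s$. Away from $\Omega^+$ the difference is at most $T^CA_1$ up to $t_w$, and $O(A/w+\gamma^{10})$ afterwards. So along the true trajectories carrying $\supp\nabla\theta$, the functions $p$ and $\Xi/R$ change by $o(1)$. These trajectories therefore avoid $\{|X|\le G^{1/4},\ |Y-Y_c|\le c\}$, and $\theta$ is constant there.
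\end{proof}

The last paragraph applies equally before $t_w$, for any seed. We collect the conclusions, using Proposition \ref{basic}(4) and Lemma \ref{wave}(4).

\begin{theorem}\label{one}
Assume (H1)--(H3), and from $t_s$ on also (H4) and (H5). Then $\|\theta\|_{C^2}\lesssim1$, and $\|\nabla u[\theta]\|_\infty\lesssim\hg^\beta+T^{-3}$ before $t_s$. After $t_s$, $\theta$ is constant on $\{|X|\le G^{1/4},\ |Y-Y_c|\le c\}$. In the coordinates $(X,Y)$ and in $C^1(\Omega^+)$, the field $V^+=V+u[\theta]$ equals
\[
(g^{\beta-2}U+Sg^{-2}Y,0)+O(T^CA_1)
\]
for $t\le t_w$. If the seed is tuned, then on $[t_w,t_e]$ it equals
\[
(U,0)+\nabla^\perp\big(2A\psi_0(Y)\cos(\kappa_0X+t\im\lambda)\big)+O(\gamma^{1/4}A+\gamma^{10}).
\]
\end{theorem}

\section{Propagation of the Cascade}

We now check that each generation provides the hypotheses for the next. We keep the units of the parent. For $t\ge t_w$ we have $d\tau/dt=\sigma_*$, and we put
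\[
x=\kappa_0X+t\im\lambda+\pi,\qquad y=\kappa_0U_c'(Y-Y_c)/\sigma_* .
\]
Consider a curve which is admissible for the next generation. By Theorem \ref{one}, for $\tau\ge1$ and $|y|\lesssim1$ it satisfies
\begin{equation}\label{pend}
\frac{dx}{d\tau}=y+O(\gamma^{1/4}),\qquad\frac{dy}{d\tau}=\sin x-\frac y\tau+O(\gamma^{1/4}).
\end{equation}
Along any curve in $\Omega^+$, the equation $\dot W=\nabla V^+W$ is the linearization of \eqref{pend}, with errors $O(\gamma^{1/4})$ in the coefficients.

\begin{lemma}[The Next Generation]\label{next}
The function \eqref{kick2} and the field $V^+$ satisfy (H1)--(H3) in the next units. If the seed is tuned, $t_s^+$ occurs when $\tau=(1+o(1))L/\beta$.
\end{lemma}

\begin{proof}
(H1) is immediate, with $p_0^+=(Y-Y_c)/r^+$. In the present units, admissible curves start within $1/T^+$ of the support of the cutoffs in \eqref{kick2}, and their velocity is within $(R^+)^{-\beta/4}$ of $V^+$. By Theorem \ref{one} they satisfy $|Y-Y_c|\lesssim\gamma L^2$ and move by at most $T^C$ in $X$. So they stay well inside $\Omega^+$. Since $\theta$ is bounded and is constant near $\Omega^+$, we have $|\nabla^ju[\theta]|\le C^jj!$ there for $j\ge1$. Also $\|\nabla V^+\|_\infty\lesssim1$. Rescaling gives (H2).

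For (H3), give a vector with components $(\delta X,\delta Y)$ the norm $|W|_t=|\delta X|+m(t)U_c'|\delta Y|$, where
\[
m=\begin{cases}T^{C'},&t\le t_w,\\ 1/\max(\sigma_*,\gamma^2),&t>t_w,\ \tau\le1,\\ (1-\frac1{2\tau})/\sigma_*,&\tau>1.\end{cases}
\]
Here $C'$ is large, and $C_1$ is chosen after $C'$. Then $|W|\lesssim|W|_t\le T^C|W|$, and the jumps of $m$ are downward.

By Theorem \ref{one}, solutions of $\dot W=\nabla V^+W$ grow in this norm by a bounded factor up to $\tau=1$. Afterwards the norm is proportional to $|\delta x|+(1-\frac1{2\tau})|\delta y|$. Since $|\cos x|\le1$,
\begin{equation}\label{rate}
\frac d{d\tau}\log|W|_t\le1-\frac1{2\tau}+O(\tau^{-2}+\gamma^{1/4}).
\end{equation}
Let $\hg^+$ start at $1/(r^+R^+T^+)$ and grow at these maximal rates. Since $\gamma^{1/4}L\ll1$, for $\tau\ge1$ we have
\[
\hg^+\approx\frac{e^\tau}{r^+R^+T^+\sqrt\tau}.
\]
This locates $t_s^+$. We only use the next generation while $\hg^+\lesssim1$.

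Finally, let $\cC_t^+$ consist of the $W$ with $|W\wedge W'|\le|W'|_t/\hg^+$ for all $W'$. The wedge product of two solutions is constant in time, so these sets satisfy (H3).
\end{proof}

The site and the tuned seed depend on the future of $V^+$, which in turn depends on the next kick. We resolve this with a fixed point.

\begin{lemma}[Choice of the Kick]\label{choice}
Suppose that the seed of the parent is tuned. Then a site and a seed for the next generation can be chosen so that, in the evolution following its kick, (H4) holds and that seed is tuned. Moreover $t_e^+<t_e$.
\end{lemma}

\begin{proof}
Put $\xi_\pm=x\pm y$ and $b(\tau)=b_0\tau_0/\tau$, where the constant $\tau_0$ is large and $b_0$ is then small. Consider the block $|\xi_+|\le2b$, $|\xi_-|\le b$, for $\tau\ge\tau_0$. By \eqref{pend}, in the block
\[
\frac{d\xi_\pm}{d\tau}=\pm\xi_\pm+O(b/\tau+b^3+\gamma^{1/4}).
\]
Hence admissible curves cannot leave through $|\xi_-|=b$. Moreover $\hat\xi=\xi_+/b$ has strictly increasing modulus whenever $|\hat\xi|\ge1$.

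Follow the line $\{p_0^+=0\}$ by the base flow of the next generation. Up to $t_w$ it stays within $1/T$ of $Y=Y_c$. From $t_w$ until $\tau=\tau_0$, in the variables $(x,\tau y)$ and the time $\log\tau$, the motion and its linearization differ by $O(\gamma^{1/4})$ from those of the exact pendulum, over an interval of length $O(\log T)$.

So at $\tau_0$ the line is close to the image of the line of rest under the exact pendulum. That image passes through the origin with tangent $(I_0(\tau_0),I_1(\tau_0))$, where $I_0,I_1>0$ are the modified Bessel functions. Hence an arc of the line crosses the block from $\hat\xi=-1$ to $\hat\xi=1$. Its labels satisfy $|X|\le T^C$, so they are far from the edges of the cutoffs in \eqref{kick2}. On this arc $-(\zeta^+)^\perp$ has positive components $(\delta x,\delta y)$.

The sets of labels which pass $\hat\xi=\pm1$ before $t_s^+$ are open and disjoint. So there is a subarc, parametrized by $\alpha\in[-1,1]$, which satisfies $|\hat\xi|\le1$ up to $t_s^+$ and has $\hat\xi(t_s^+)=\pm1$ at $\alpha=\pm1$.

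In the block $\cos x=1-O(\tau^{-2})$. Thus $\delta x,\delta y$ stay positive, \eqref{rate} is an equality, and $\delta y/\delta x=1+O(1/\tau)$. For $t\ge t_s^+$, and while the site is in the block, it follows that
\[
g^+\approx\hg^+,\qquad (g^+)'/g^+=(1+o(1))\sigma_*,\qquad S^+=U_c'+O(\sigma_*).
\]
Before $g^+$ reaches $1$, $\tau$ increases by only $O(\log T^+)=o(L)$. After rescaling, these estimates are \eqref{sweep}, with $\sigma^+=\sigma_*(t_s^+)/T^+$ and $S_0^+=U_c'/T^+$.

Let $\mathcal X$ be the product of $[-1,1]$ and the set of seeds of the next generation. It is convex, and compact in $\R^2\times L^2$. Given a point of $\mathcal X$, make the corresponding kick. Follow the evolution until $|\hat\xi|=2$, $A^+=A_1^+$ or $g^+=1$, whichever comes first. Theorem \ref{one} applies up to that time. So the solution is smooth there, by the continuity argument given after this proof, and it depends continuously on the point.

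Let $\phi(t)\in[0,1]$ be a continuous function of $|\hat\xi(t)|$ and $A^+(t)$. We require that it equal $1$ when $|\hat\xi|\le1$ and $A^+\le A_1^+/2$, and that it vanish when $|\hat\xi|=2$ or $A^+=A_1^+$. Put $\phi=0$ after the stopping time. In the next units, define $\tilde g$ and $\tilde S$ by $\tilde g(t_s^+)=g^+(t_s^+)$ and
\[
\tilde g'/\tilde g=\phi\,(g^+)'/g^++(1-\phi)\sigma^+,\qquad\tilde S=\phi S^++(1-\phi)S_0^+ .
\]
Also put $\iota=\hat\xi(t_s^+)+\int_{t_s^+}^\infty\phi\,\hat\xi'\,dt$.

Send the given point to the projection of $\alpha-\iota$ on $[-1,1]$, together with the seed tuned for $(\tilde g,\tilde S)$. This is a continuous map of $\mathcal X$ into itself. By Schauder's theorem it has a fixed point.

At the fixed point, as long as $\phi=1$ we have $(\tilde g,\tilde S)=(g^+,S^+)$. Hence $A^+\le\exp(-(T^+)^{1/100})$, and $\phi$ can leave $1$ only after $|\hat\xi|$ reaches $1$. If $|\hat\xi|$ reached $1$, then $|\iota|\ge1$, and the fixed point equation would force $\alpha=-\operatorname{sgn}\iota$. This is impossible, since $\iota$ has the sign of $\alpha$ at $\alpha=\pm1$. So $\phi=1$ until $g^+=1$, and the seed is tuned.

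The rest of the life of the next generation lasts $o(1)$ in the present units. During it $\hg^+\approx g^+\approx1$ and $\tau=(1+o(1))L/\beta$. Thus $t_e^+<t_e$.
\end{proof}

We spell out the continuity argument. Suppose that finitely many generations are present. Assume that each has $C^2$ norm at most $T$ in its own units, and that its descendants are supported in its $\Omega^+$. Then the sum remains smooth by Proposition \ref{basic}. By \eqref{speed}, all fluid trajectories carrying a generation or its descendants are admissible for that generation. Starting from the oldest generation, Theorem \ref{one} and Lemma \ref{next} apply in turn to each one, and they strictly improve both assumptions. The assumptions therefore persist for the whole life of the youngest seeded generation, or until the next seeding time if that comes first.

\begin{proof}[Proof of Theorem \ref{main}]
For generation $1$ take the artificial field $V=T^{-1}(x_1,-x_2)$ for $t<0$ and $V=0$ for $t\ge0$. Take $\hg=\min(1,e^{t/T})$, $p_0=\hg(t_b)x_2$ and $\chi_0=\chi(|x|/(CR))$. Let $\cC_t$ be the disc of radius $1/\hg$, and let the site start at the origin. Then (H1)--(H4) hold with $g=\hg$ and $S=0$, and we use the tuned seed. Lemmas \ref{next} and \ref{choice} construct all later generations.

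We keep only the times $t\ge0$ and return to the original units. Let $t_n$ be the seeding time of generation $n$, and let $K_n=T_2\cdots T_n$ be its inverse unit of time. The $t_n$ increase, are positive for $n\ge2$, and stay below the time $t_e$ of generation $1$. Let $T_*<\infty$ be their limit.

The sum $\Theta$ of all generations solves \eqref{gsqg} on $[0,T_*)$, except for the kicks at $t_2,t_3,\dots$. By Theorem \ref{one} and (H1),
\begin{equation}\label{bkm}
\int_0^{t_n}\|\nabla u[\Theta]\|_\infty\,dt\lesssim\sum_{j<n}T_j^2+\frac{L_n^{1/4}}{T_n}\,T_nL_n^{1/4}\lesssim L_n^{1/2}.
\end{equation}
At the time $t_w$ of generation $n$ we have $\|\nabla u[\Theta]\|_\infty\gtrsim K_n$, because $U_c'>0$. If $\ell_n$ is the unit of length of generation $n$, its $C^{\beta'}$ norm is $O(K_n\ell_n^{\beta-\beta'})$. This is summable for $\beta'<\beta$.

The kick \eqref{kick1}--\eqref{kick2} at $t_n$ has amplitude $O(e^{-L_n})$, and each derivative costs at most $\exp(CL_{n-1})$. So its $E$ norm is at most $e^{-L_n/2}$. Its $H^m$ norm is at most $e^{-L_n/2}$ as well, for all $n\ge2$ if $m\le5$, and for large $n$ in general.

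Let $\theta^{(n)}$ be the exact solution of \eqref{gsqg} which equals $\Theta$ on $[t_n,t_{n+1})$, where $t_1$ is replaced by $0$. We claim that it extends back to $t=0$, and that on $[0,t_n]$
\begin{equation}\label{shadow}
\begin{gathered}
\|\theta^{(n)}-\theta^{(n-1)}\|_E\le e^{-L_n/3},\qquad\|\theta^{(n)}-\theta^{(n-1)}\|_{H^4}\le e^{-cL_n},\\
\|\theta^{(n)}\|_{H^m}\le C_me^{C_mL_n^{1/2}}.
\end{gathered}
\end{equation}
Assume this for smaller indices. Then $\theta^{(n-1)}$ satisfies \eqref{bkm}, and hence the last bound of \eqref{shadow} on $[0,t_n]$.

Solve backward from $t_n$. As long as the $H^4$ difference is at most $1/T_*$, the solution $\theta^{(n)}$ satisfies \eqref{bkm} too. Proposition \ref{basic}(1)--(3) then gives the first and third bounds. Interpolation between $E$ and $H^5$ gives the second, and closes the argument.

By \eqref{shadow} and interpolation, $\theta^{(n)}$ converges in every $H^m$, uniformly on compact subsets of $[0,T_*)$, to a smooth solution $\theta$. The $\theta^{(n)}$ are uniformly bounded in $C^{\beta'}$ for each $\beta'<\beta$, and their supports have uniformly bounded measure. Their velocities are therefore uniformly bounded, and $\theta(0)$ has compact support.

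Finally, $\theta-\Theta$ is bounded in $H^4$ on $[0,T_*)$. So $\theta$ is bounded in $C^{\beta'}$, while $\|\nabla u[\theta]\|_\infty$ is unbounded as $t\uparrow T_*$. By Proposition \ref{basic}(1), its time integral diverges.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Proposition \ref{basic}]
Let $\theta_j$ be the homogeneous Littlewood--Paley pieces of $\theta$, and let $S_j$ sum the pieces of index below $j-3$. Write $u=u[\theta]$.

(1) Use Bony's decomposition of $u\cdot\nabla\theta$. The sum of the terms $S_ju\cdot\nabla\theta_j$ and the sum of the terms with comparable frequencies obey the stated bound by the usual transport estimates \cite{bcd}.

The remaining sum is $\sum_j\nabla S_j\theta\cdot\nabla^\perp\Lambda^{\beta-2}\theta_j$. As an operator on the high frequency factor, it has the purely imaginary symbol $i\nabla S_j\theta\cdot\xi^\perp|\xi|^{\beta-2}$. Its symmetric part in $\dot H^m$ is therefore a sum of commutators of $\nabla S_j\theta$ with multipliers at frequency $2^j$, together with terms of comparable frequencies. Each commutator has norm $O(2^{j(\beta-2)}\|\nabla^2S_j\theta\|_\infty)$. This is $O(\|\nabla u\|_\infty)$, since $\|\theta_i\|_\infty\lesssim2^{-i\beta}\|\nabla u\|_\infty$ and $\beta<2$.

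(2) The group generated by $W\cdot\nabla$ is unitary on $L^2$ and has norm at most $e^{|t|\|\nabla W\|_\infty}$ on $\dot H^1$. Interpolation and duality give the same bound on $\dot H^{\beta/2-1}$, whose norm is $\|\cdot\|_E$. Differentiate at $t=0$.

(3) After an integration by parts, the first identity reduces to $u[h]\cdot\nabla(k*h)=0$. Hence the second expression equals $\langle\nabla k*h,\theta u^d[h]\rangle$. The symbol of $u^d$ is $O(|\xi|^{\beta-1}(1+d|\xi|)^{-4})$, so $\|u^d[h]\|_{H^1}\lesssim\|h\|_E$. Also $\|\nabla k*h\|_{\dot H^{-\beta/2}}=\|h\|_E$, and $H^1\subset\dot H^{\beta/2}$.

(4) Sum $2^{j\beta}\min(\|\theta\|_\infty,2^{-2j}\|\nabla^2\theta\|_\infty)$ over $j\in\mathbb Z$.
\end{proof}

\end{document}
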